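\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\D}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sq}{\mathrm{Sq}}

\begin{document}

\title[Widths of the space of cycles]{The widths of all cohomology classes of the space of cycles in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each mod 2 cohomology class of the space of relative $k$-cycles in the $n$-ball has a min-max volume, called its width. We determine all these widths up to a factor depending only on $n$. In the first part we remove the exponential loss from Guth's lower bound for towers of Steenrod squares, and show that the contributions of distinct towers add up in a cup product. In the second part we attain these bounds with unions of explicit families, and obtain a two-term asymptotic formula for the whole spectrum.
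\end{abstract}

\maketitle

\section{Introduction}

Since the work of Gromov \cite{Gr88}, the min-max values of the volume on a space of cycles have been regarded as a nonlinear spectrum, indexed by the cohomology classes of that space. The best known results about this spectrum are the growth estimates of Gromov and Guth \cite{Gr03,Gu} and the Weyl law of Liokumovich, Marques and Neves \cite{LMN}.

\medskip

These results concern the powers of a single class. For hypersurfaces in a ball there are no other classes. In higher codimension the cohomology ring has infinitely many generators, and the problem of estimating the width of every class, which Guth took up in \cite{Gu}, has to our knowledge remained open. The purpose of this paper is to solve it up to a dimensional constant. We begin with the notation.

\medskip

Fix integers $1\le k<n$ and put $m=n-k$. All coefficients are in $\Z_2$. Let $\cZ$ be the space of relative flat $k$-cycles in the unit ball $B\subset\R^n$, with the flat topology, and let $\M$ denote the mass. A \emph{family} is a continuous map $\Phi:X\to\cZ$ defined on a compact polyhedron. The \emph{width} of a nonzero class $\alpha\in H^*(\cZ)$ is
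$$V(\alpha)=\inf\Big\{\sup_{x\in X}\M(\Phi(x))\ :\ \Phi^*\alpha\ne0\Big\}.$$
By Almgren's theorem \cite{Al}, $\cZ$ is weakly equivalent to $K(\Z_2,m)$. Let $\lambda\in H^m(\cZ)$ be its fundamental class. For a class $\alpha$ of degree $q$ write $\Sq_i\alpha=\Sq^{q-i}\alpha$, so that $\Sq_0\alpha=\alpha^2$. A \emph{tower} is an operation
$$w=\Sq_0^{Q_0}\Sq_1^{Q_1}\cdots\Sq_{m-1}^{Q_{m-1}},\qquad Q_i\ge0,$$
where the exponents denote iteration. Serre \cite{Se} proved that $H^*(\cZ)$ is the polynomial ring on the classes $w\lambda$ with $Q_0=0$. Writing exponents in base two, one sees that the products
$$\lambda_T=\prod_{w\in T}w\lambda,\qquad T\text{ a finite set of towers},$$
form a basis of $H^*(\cZ)$. We set
$$v(w)=\prod_{i=0}^{m-1}2^{\frac{n-k-i}{n-i}Q_i}\qquad\text{and}\qquad v(T)=\sum_{w\in T}v(w).$$
The letters $c$ and $C$ stand for positive constants depending only on $n$, and $\asymp$ means equality up to such constants.

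\medskip

It is known that $V(\lambda^p)\asymp p^{m/n}$ \cite{Gr03,Gu} and that $V(\lambda^p)p^{-m/n}$ converges \cite{LMN}. On Riemannian manifolds, the corresponding Weyl law was proved in \cite{LMN} for $k=n-1$, in \cite{GL,St} for $k=1$, and very recently in \cite{WL} for the remaining values of $k$. Beyond the powers of $\lambda$, the main result is Guth's estimate \cite[Theorem 2]{Gu}: for every small $\varepsilon>0$,
\begin{equation}\label{guth}
c(n,\varepsilon)\prod_{i=0}^{m-1}(2-\varepsilon)^{\frac{n-k-i}{n-i}Q_i}\le V(w\lambda)\le C\,v(w).
\end{equation}
The ratio of the two sides is exponential in the $Q_i$. Moreover, upper bounds for individual classes give no upper bound for their sum, since a family may detect two classes without detecting their sum. The asymptotic behaviour of the widths attached to Steenrod operations is also one of the questions listed in \cite[Section 1]{LMN}.

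\medskip

We prove (Theorem \ref{main}) that, for every nonempty finite collection $\mathcal T$ of finite sets of towers,
\begin{equation}\label{main0}
V\Big(\sum_{T\in\mathcal T}\lambda_T\Big)\ \asymp\ \min_{T\in\mathcal T}\ \sum_{w\in T}v(w).
\end{equation}
This covers every nonzero class. In particular \eqref{guth} holds with $\varepsilon=0$. For curves in the $3$-ball, for instance, \eqref{main0} gives
$$V\Big(\prod_{j\ge0}(\Sq_1^j\lambda)^{p_j}\Big)\asymp\sum_{j\ge0}2^{j/2}p_j^{2/3}.$$

\medskip

These estimates have a parallel in the principle used by Colbois and El Soufi \cite{CE} for extremal eigenvalues of the Laplacian. They compare an extremal domain of high order with a disjoint union of rescaled extremal domains of lower order. The orders add up while the pieces share the total volume, and this yields subadditivity and superadditivity inequalities whose equality case means that unions are optimal (see also \cite{WK}). For widths, the Lusternik--Schnirelmann argument of \cite{Gr03,Gu} applies the same principle to disjoint balls, and shows that $V^{n/m}$ is superadditive under cup product, up to a constant. Formula \eqref{main0} says more: on distinct towers $V$ itself is additive, so that unions of optimal families are optimal, again up to a constant.

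\medskip

To reach the lower bound (Theorem \ref{lower}), we let the pieces that share the mass depend on the cycle. Two ingredients make this possible. The first is a vanishing criterion for $\Sq_i^Q$ which treats all $Q$ operations at once (Proposition \ref{vanish}). It replaces the successive bisections of \cite{Gu}, so that a constant is lost only a bounded number of times. The second is a way of dividing the mass among different towers, by scale and by density (Lemma \ref{split}).

\medskip

The second part of the paper deals with upper bounds. We construct one family for each tower and show that every class is detected by a suitable union of these families. As an application, let $N(L)$ be the codimension in $H^*(\cZ)$ of the subspace formed by $0$ and the classes of width greater than $L$. This is the counting function of the whole spectrum. With $\tau=\log_2L$, we obtain (Corollary \ref{count})
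\begin{equation}\label{count0}
\log_2N(L)=\frac1{m!}\binom nk\Big(\tau^m-m(m-1)\,\tau^{m-1}\log_2\tau\Big)+O(\tau^{m-1}).
\end{equation}
The extension of \eqref{main0} to compact Riemannian manifolds closes the paper.

\section{Lower bounds for products of Steenrod towers}

We use two facts from Almgren's theory \cite{Al}.

\begin{itemize}
\item[(A1)] Let $\Phi$ be a family over a finely subdivided closed $m$-manifold $X$. Suppose that a chain map sends each vertex $x$ to $\Phi(x)$ and each $j$-cell, $j\ge1$, to a relative $(k+j)$-chain of sufficiently small mass. Then the images of the $m$-cells add up to $\langle\Phi^*\lambda,[X]\rangle\,[B]$. See \cite[Section 2]{LMN}.
\item[(A2)] There is $\varepsilon_0>0$ such that a family of bounded mass and of flat norm $\mathcal F<\varepsilon_0$, over a polyhedron of dimension at most $m$, is null-homotopic. See \cite[Theorem 2.3]{GL}. Restricting to the $m$-skeleton, we get $\Phi^*\lambda=0$ for such families in any dimension.
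\end{itemize}

Dilations multiply all widths by the same factor, so we may replace $B$ by any ball whose radius depends only on $n$. A class and its pull-back under a projection are denoted by the same letter. As the coefficients form a field, a class vanishes on an open subset of a polyhedron as soon as it vanishes on all compact subpolyhedra of that subset. In this section all classes $\alpha$ are homogeneous of positive degree, and $I=[0,1]^n$.

\begin{thm}\label{lower}
For every finite set $T$ of towers, $V(\lambda_T)\ge c\,v(T)$.
\end{thm}

The proof needs some topological preparation. Fix $0\le i<n$. Let $Z_0=E_0$ be a point, and put
$$Z_{Q+1}=(S^i\times Z_Q\times Z_Q)/\Z_2,\qquad E_{Q+1}=S^i\times E_Q\times Z_Q,$$
where $\Z_2$ acts antipodally on $S^i$ and exchanges the other two factors. Then $Z_Q$ is a closed connected manifold of dimension $i(2^Q-1)$, and $E_Q\to Z_Q$ is a covering with $2^Q$ sheets. These spaces are those of Gromov's proof of the waist inequality \cite{Gr03}. For $Q=1$ the following statement is Guth's vanishing lemma \cite{Gu}.

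\begin{lem}\label{norm}
Let $Y$ be a compact polyhedron and $\alpha\in H^q(Y)$. If $\alpha$ vanishes on an open set $O\subset Y\times E_Q$ which projects onto $Y\times Z_Q$, then $\Sq_i^Q\alpha=0$.
\end{lem}

\begin{proof}
We use the multiplicative transfer $\mathcal N$ of a covering with $P$ sheets \cite{FM}, which is built from Steenrod's external power \cite[Chapter VII]{SE}. A class $\beta$ of degree $q$ on the total space is given by a map to $K=K(\Z_2,q)$. This induces a map from the base to $(E\Sigma_P)_+\wedge_{\Sigma_P}K^{\wedge P}$, and $\mathcal N\beta$ is the pull-back of the external power of the fundamental class. The operation $\mathcal N$ is natural, multiplicative and compatible with composition of coverings. For a double covering with class $\omega\in H^1$, involution $\iota$ and additive transfer $\mathrm{tr}$, one has
$$\mathcal N(\beta+\beta')=\mathcal N\beta+\mathcal N\beta'+\mathrm{tr}(\beta\cdot\iota^*\beta'),$$
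and $\mathcal N\beta=\sum_j\omega^j\,\Sq_j\beta$ if $\beta$ comes from the base.

Let $\mathcal N_Q\alpha\in H^*(Y\times Z_Q)$ be the transfer of $\alpha$ from $Y\times E_Q$. Some compact subpolyhedron of $O$ still meets every fibre, and $\alpha$ is represented by a map sending it to the base point of $K$. The induced map on $Y\times Z_Q$ is then constant, so $\mathcal N_Q\alpha=0$.

It remains to check, by induction on $Q$, that the slant product $\mathcal N_Q\alpha/[Z_Q]$ equals $\Sq_i^Q\alpha$. Write $\mathcal N_Q\alpha=\sum_e\alpha_e\times e$, where $e$ runs over a homogeneous basis of $H^*(Z_Q)$ with top class $e_0$. Then
$$\mathcal N_{Q+1}\alpha=\sum_{e,j}\Sq_j\alpha_e\times\omega^j\mathcal Ne+\sum_{e<e'}\alpha_e\alpha_{e'}\times\mathrm{tr}(1\times e\times e').$$
The classes $\mathrm{tr}(1\times e\times e')$ have degree less than $\dim Z_{Q+1}$. Since $\omega^{i+1}=0$, only the term $e=e_0$, $j=i$ of the first sum contributes. The class $\mathcal Ne_0$ is dual to the copy of $\R P^i$ given by a diagonal point of $Z_Q\times Z_Q$. Thus $\mathcal N_{Q+1}\alpha/[Z_{Q+1}]=\Sq_i\alpha_{e_0}$.
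\end{proof}

Call a compact set $S\subset I$ \emph{thin} if it is covered by finitely many cubes whose sides satisfy $\sum r_j^{\,n-i}<\varepsilon_1$. The constant $\varepsilon_1=\varepsilon_1(n)<1$ is fixed by the next lemma, whose proof uses random cones in the manner of \cite{Gr10}. Let $\Gamma$ be the abstract simplicial complex of all subsets of $I$ with at most $i+1$ points. Let $\pi:\Gamma\to I$ be the map which is the identity on vertices and is affine on simplices.

\begin{lem}\label{thin}
If $\varepsilon_1$ is small enough, one can assign to each thin set $S$ a nonempty $(i-1)$-connected subcomplex $\Gamma(S)\subset\Gamma$ such that $\pi(\Gamma(S))\cap S=\emptyset$, and $\Gamma(S')\subset\Gamma(S)$ whenever $S\subset S'$.
\end{lem}

\begin{proof}
For $F\subset I$ with $|F|\le i+1$, let $b(F)$ be the probability that $S$ meets the convex hull of $F$ and $i+1-|F|$ independent uniform points of $I$. Let $0<\delta<1$, and call $F$ \emph{good} if $b(F')<\delta^{\,i+1-|F'|}$ for all $F'\subset F$. The good sets form a subcomplex $\Gamma(S)$, which decreases as $S$ increases. Its image avoids $S$, because $b(F)=1$ when the convex hull of $F$ meets $S$.

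A fixed convex combination of $i+1$ uniform points has density at most $(i+1)^n$, and the standard $i$-simplex has an $r$-net with $Cr^{-i}$ points. Hence a random $i$-simplex meets a given cube of side $r\le1$ with probability at most $Cr^{n-i}$. So $b(\emptyset)\le C\varepsilon_1$, and the empty set is good once $C\varepsilon_1<\delta^{i+1}$.

If $|F|\le i$, then $b(F)=\int_Ib(F\cup\{y\})\,dy$. If $F$ is also good, Markov's inequality shows that $F\cup\{y\}$ is good for all $y$ outside a set of measure at most $2^i\delta$. Consequently, a subcomplex of $\Gamma(S)$ of dimension less than $i$, with fewer than $(2^i\delta)^{-1}$ simplices counting the empty one, is the base of a cone in $\Gamma(S)$.

Let $\Lambda(\emptyset)$ be a vertex of $\Gamma(S)$. For good $F$ with $1\le|F|\le i$, let $\Lambda(F)$ be a cone in $\Gamma(S)$ over the union of the simplex $F$ and the complexes $\Lambda(F')$, $F'\subsetneq F$. By induction, $\Lambda(F)$ has dimension at most $|F|$ and a number of simplices bounded in terms of $n$. So these cones exist if $\delta$ is small. The inclusion of the $(i-1)$-skeleton into $\Gamma(S)$ and the constant map to $\Lambda(\emptyset)$ both send each simplex $F$ into the contractible complex $\Lambda(F)$. They are therefore homotopic.
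\end{proof}

The following criterion is the topological core of the paper. As in the theory of the Schwarz genus \cite{Sch}, it comes from a section of a fibrewise join. Note that the dimension of $Y$ plays no role.

\begin{prop}\label{vanish}
Let $Y$ be a compact polyhedron and $\alpha\in H^q(Y)$. Consider finitely many compact sets $S_j\subset I$ and continuous functions $\varphi_j:Y\to\R$, and put $S(y)=\bigcup\{S_j:\varphi_j(y)\ge0\}$. Assume that
\begin{itemize}
\item[i)] $\alpha$ vanishes on $\{(y,z)\in Y\times I:z\notin S(y)\}$;
\item[ii)] $S(y)$ is thin for every $y$;
\item[iii)] at every $y$, fewer than $2^Q$ of the functions $\varphi_j$ vanish.
\end{itemize}
Then $\Sq_i^Q\alpha=0$.
\end{prop}

\begin{proof}
Put $P=2^Q$ and let $J$ be the set of indices. By compactness there is $\delta>0$ such that, for every $y$, the union of the $S_j$ with $\varphi_j(y)>-\delta$ is thin, and fewer than $P$ indices satisfy $-\delta<\varphi_j(y)\le0$. Define $\phi:Y\to[0,1]^J$ by truncating each $1+\varphi_j/\delta$ to $[0,1]$. Let $K$ be the smallest subcomplex of the cube $[0,1]^J$ containing $\phi(Y)$. Then $\dim K\le P-1$.

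For a face $\kappa$ of $K$, let $S_\kappa$ be the union of those $S_j$ for which the $j$-th coordinate is identically $1$ on $\kappa$. This set is thin. If $\kappa'\subset\kappa$, then $\Gamma(S_{\kappa'})\subset\Gamma(S_\kappa)$. If $\kappa$ is the smallest face containing $\phi(y)$, then $S_\kappa=S(y)$.

Consider the bundle over $K\times Z_Q$ whose fibre at $(\xi,\zeta)$ is the join of $P$ copies of $\Gamma$, indexed by the points of $E_Q$ above $\zeta$. The join of $P$ copies of $\Gamma(S_\kappa)$ is $((i+1)P-2)$-connected, while
$$\dim(K\times Z_Q)\le(i+1)(P-1)\le(i+1)P-1.$$
Triangulating $Z_Q$ and proceeding cell by cell, we obtain a section whose values over $\kappa\times Z_Q$ lie in the join of the copies of $\Gamma(S_\kappa)$.

Such a section consists of a continuous function $t:K\times E_Q\to[0,1]$, with sum $1$ on each fibre of the covering, and a continuous map $\gamma:\{t>0\}\to\Gamma$ which takes its values in $\Gamma(S_\kappa)$ over $\kappa$. The open set $O=\{(y,e):t(\phi(y),e)>0\}$ projects onto $Y\times Z_Q$. Its projection to $Y$ factors through the set in i), by the map $(y,e)\mapsto(y,\pi\gamma(\phi(y),e))$. Hence $\alpha$ vanishes on $O$, and Lemma \ref{norm} applies.
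\end{proof}

We now describe how mass is accounted for. Let $\D_s$ be the set of closed dyadic subcubes of $I$ of side $2^{-s}$. For a cube $R$, let $aR$ be the concentric cube $a$ times as large. Let $X$ be a compact polyhedron and $\alpha\in H^q(X)$. A \emph{weight of level $s$} for $\alpha$ is a collection $u=(u_\sigma)_{\sigma\in\D_s}$ of nonnegative continuous functions on $X$ such that $\alpha$ vanishes on the open set
$$U(u)=\{(x,z)\in X\times I\ :\ u_\sigma(x)<1\text{ for all }\sigma\ni z\}.$$
Its \emph{total} is the function $|u|=\sum_\sigma u_\sigma$. A weight remains a weight when its functions are increased. A weight of level $0$ is a single function $f$ such that $\alpha$ vanishes on $\{f<1\}$.

Given $u$ and $i$, put $d=n-i$. Define continuous functions on $X$ by
$$h(\sigma)=2^{-sd}\min(1,2u_\sigma),\qquad h(R)=\min\Big(2^{-td},\sum_{R'\in\D_{t+1},\,R'\subset R}h(R')\Big),$$
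for $\sigma\in\D_s$ and $R\in\D_t$, $t<s$. By induction, the cubes $\sigma\subset R$ with $u_\sigma\ge\frac12$ are covered by dyadic cubes of side $r_j\ge2^{-s}$ with $\sum r_j^d\le h(R)$. The sums $H_t=\sum_{R\in\D_t}h(R)$ satisfy
\begin{equation}\label{H}
0\le H_0\le H_1\le\dots\le H_s\le2^{1-sd}|u|.
\end{equation}

\begin{lem}\label{block}
Let $u$ be a weight of level $s$ for $\alpha$, let $0\le t\le s$ and $2^Q\ge2n$. Let $\chi\ge0$ be a continuous function with $\chi(\theta)=1$ for some $\theta\in[\frac12,1)$. Then
$$u'_R=C\sum_{R'\in\D_t,\,R'\subset5R}\Big(2^{td}h(R')+2^{-Q}\sum_{\sigma\in\D_s,\,\sigma\subset R'}\chi(u_\sigma)\Big)$$
is a weight of level $t$ for $\Sq_i^Q\alpha$.
\end{lem}

\begin{proof}
For $z\in I$ put $a(z)=(1-2^{-t})z$ and $\psi_z(y)=a(z)+2^{-t}y$. The cube $\psi_z(I)$ lies in $I$ and contains $z$. For $\sigma\in\D_s$ and $\tau\in\D_{s-t}$, the set of $a\in\R^n$ such that $a+2^{-t}\tau$ meets $\sigma$ is a box. Move each facet of each of these boxes outwards by less than $2^{-s}$, so that no two facets lie in the same hyperplane. A point then lies on the boundary of at most $n$ boxes. Let $c_{\sigma\tau}$ be the signed distance to the boundary of the enlarged box, positive inside.

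Let $Y$ be a compact subpolyhedron of $U(u')$. We apply Proposition \ref{vanish} with
$$S_{\sigma\tau}=\tau,\qquad\varphi_{\sigma\tau}(x,z)=\min\big(u_\sigma(x)-\theta,\ c_{\sigma\tau}(a(z))\big).$$
If $y\notin S(x,z)$ and $\psi_z(y)\in\sigma$, then $u_\sigma(x)<\theta$. So $(x,z,y)\mapsto(x,\psi_z(y))$ maps the set in i) into $U(u)$, which proves i).

Let $(x,z)\in Y$ and $z\in R\in\D_t$, so that $u'_R(x)<1$. If $c_{\sigma\tau}(a(z))\ge0$, then $\sigma\subset5R$ and $\psi_z(\tau)\subset5\sigma$. For a given $\sigma$ this happens for at most $4^n$ cubes $\tau$. It follows that $S(x,z)$ is covered by cubes with
$$\sum r_j^d\le5^d2^{td}\sum_{R'\subset5R}h(R')<5^d/C.$$
It also follows that the number of functions $\varphi_{\sigma\tau}$ vanishing at $(x,z)$ is at most
$$n+4^n\,\#\{\sigma\subset5R:u_\sigma(x)=\theta\}<n+4^n2^Q/C.$$
For large $C$, these estimates give ii) and iii).
\end{proof}

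A \emph{word} is an expression $w=\Sq_0^{Q_0}\cdots\Sq_{n-1}^{Q_{n-1}}$. Its \emph{letters} are the $i$ with $Q_i>0$. We put
$$|w|=\sum_iQ_i,\qquad\rho(w)=\sum_i\frac{Q_i}{n-i}.$$
Towers are the words with letters less than $m$, and for them $v(w)=2^{|w|-k\rho(w)}$.

\begin{lem}\label{word}
Let $u$ be a weight of level $s$ for $\alpha$, let $0\le t\le s$ and $A\ge0$, and let $w$ be a word with $\rho(w)\le s-t+A$. Then
$$u'_R=C(n,A)\,2^{-|w|}\sum_{\sigma\in\D_s,\,\sigma\subset(4n+1)R}u_\sigma$$
is a weight of level $t$ for $w\alpha$.
\end{lem}

\begin{proof}
For any $Q$ and any $t\le s$, the functions
\begin{equation}\label{crude}
C\,2^{-\min(Q,\,(s-t)(n-i))}\sum_{\sigma\subset5R}u_\sigma,\qquad R\in\D_t,
\end{equation}
form a weight for $\Sq_i^Q\alpha$. If $2^Q\ge2n$, this follows from Lemma \ref{block} with $\chi(r)=2r$. Otherwise, for large $C$, they form a weight for $\alpha$, hence also for $\Sq_i^Q\alpha$.

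The integers $\max(0,\lfloor Q_i/(n-i)-A\rfloor)$ have sum at most $s-t$. So there are levels $s=s_n\ge\dots\ge s_0=t$ with $s_{i+1}-s_i\ge Q_i/(n-i)-A-1$. Apply \eqref{crude} from level $s_{i+1}$ to level $s_i$, for $i=n-1,\dots,0$. At each step a given cube lies in $5R$ for at most $5^n$ cubes $R$, and the result follows.
\end{proof}

Lemma \ref{word} is enough to remove $\varepsilon$ from \eqref{guth}. For products we need to serve all values of $Q$ out of the same total $|u|$. The two terms of Lemma \ref{block} will be shared in different ways. The second is shared by giving each $Q$ its own value of $\theta$. The first is replaced by a telescoping difference, in the spirit of the Carleson packing conditions of \cite{DS}, at the price of a bounded number of further operations.

\begin{lem}\label{split}
Let $1\le i<n$ and $d=n-i$. There is an integer $g=g(n)\ge1$ with the following property. Let $u$ be a weight of level $s$ for $\alpha$, and let $\eta$ be a word with letters less than $i$ and $|\eta|=(d+1)g$. For each $Q\ge0$ such that $s_Q:=s-\lceil Q/d\rceil-g\ge0$, the class $\eta\,\Sq_i^Q\alpha$ has a weight $u^Q$ of level $s_Q$, and
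$$\sum_Q2^Q|u^Q|\le C|u|.$$
\end{lem}

\begin{proof}
Note that $\rho(\eta)\le g$. The boundedly many $Q$ with $2^Q<2n$ are covered by Lemma \ref{word}. For the other $Q$, choose continuous functions $0\le\chi_Q\le1$ with maximum $1$ and with disjoint supports in $(\frac12,1)$. Then $\sum_Q\chi_Q(r)\le2r$ for $r\ge0$.

Fix $Q$ and put $t=s_Q+g$. Apply Lemma \ref{block} at level $t$ with $\chi_Q$, and then Lemma \ref{word} to $\eta$ with $A=0$. We obtain the following weight of level $t-g$ for $\eta\,\Sq_i^Q\alpha$:
$$u'_R=C_12^{-(d+1)g}\sum_{R_1\in\D_{t-g},\,R_1\subset(4n+5)R}\Big(2^{td}h(R_1)+G(R_1)\Big).$$
Here $C_1$ does not depend on $g$, and
$$G(R_1)=2^{td}\Big(\sum_{R'\in\D_t,\,R'\subset R_1}h(R')-h(R_1)\Big)+2^{-Q}\sum_{\sigma\subset R_1}\chi_Q(u_\sigma)\ \ge0.$$
Since $2^{td}h(R_1)\le2^{gd}$, the terms $2^{td}h(R_1)$ contribute at most $C_1(4n+5)^n2^{-g}$ to $u'_R$. Choose $g$ so that this is at most $\frac12$, and let $u^Q_R$ be twice the contribution of the terms $G(R_1)$. Then $u^Q_R<1$ implies $u'_R<1$, so $u^Q$ is a weight. As $Q+td\le sd$, we have
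$$2^Q|u^Q|\le C\Big(2^{sd}(H_t-H_{t-g})+\sum_\sigma\chi_Q(u_\sigma)\Big).$$
Each value of $t$ arises from at most $d$ values of $Q$. Summing over $Q$ and using \eqref{H} completes the proof.
\end{proof}

\begin{prop}\label{share}
Let $u$ be a weight of level $s$ for $\alpha$, and let $A\ge0$. For each word $w$ with $|\rho(w)-s|\le A$, there is a continuous function $f_w\ge0$ on $X$ such that $w\alpha$ vanishes on $\{f_w<1\}$, and
$$\sum_w2^{|w|}f_w\le C(n,A)\,|u|.$$
\end{prop}

\begin{proof}
We prove this for the words with letters at most $i$, by induction on $i$. Put $d=n-i$ and write $w=w'\Sq_i^Q$, where $w'$ has letters less than $i$.

The number of words under consideration with $\rho(w')\le A+(d+1)g+1$ is bounded in terms of $n$ and $A$. Each of them is handled by Lemma \ref{word} with $t=0$. For $i=0$ there are no other words.

For the remaining words, $|w'|\ge\rho(w')>(d+1)g$ and $s-Q/d\ge\rho(w')-A>g+1$. Thus $s_Q\ge0$, and $w'=w''\eta$ with $|\eta|=(d+1)g$. Moreover $|\rho(w'')-s_Q|\le A+g+1$. Fix $\eta$ and $Q$, and apply the induction hypothesis to the class $\eta\,\Sq_i^Q\alpha$ with the weight $u^Q$ of Lemma \ref{split}. This gives functions $f_w$ with
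$$\sum_{w''}2^{|w|}f_w\le C(n,A)\,2^{Q}|u^Q|.$$
It remains to sum over $Q$ and over the boundedly many words $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Assume that $B$ contains all unit balls centred in $I$. Let $\Phi:X\to\cZ$ be a family of bounded mass with $\Phi^*\lambda_T\ne0$, and put $\alpha=\Phi^*\lambda$. Choose an integer $s\ge\max_{w\in T}\rho(w)$.

For $z\in I$, let $\Phi_z(x)\in\cZ$ be the restriction of $\Phi(x)$ to the ball $B(z,2^{-s})$, rescaled to $B$. This is the push-forward of $\Phi(x)$ by a homothety followed by the nearest point projection onto $B$, so it is continuous in $(x,z)$. Letting the small ball grow to $B$ gives a homotopy from $(x,z)\mapsto\Phi_z(x)$ to $(x,z)\mapsto\Phi(x)$. By (A2), the functions
$$u_\sigma(x)=\varepsilon_0^{-1}\max_{z\in\sigma}\mathcal F(\Phi_z(x))$$
form a weight of level $s$ for $\alpha$. The flat norm is at most the mass, and the cubes $3\sigma$ have bounded overlap. Hence $|u|(x)\le C2^{ks}\M(\Phi(x))$.

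For $w\in T$ put $\tilde w=w\,\Sq_m^{Q}$, with $Q=\lfloor k(s-\rho(w))\rfloor$. These words are distinct. Since $\alpha$ has degree $m$, we have $\Sq_m\alpha=\alpha$ and so $\tilde w\alpha=w\alpha$. Moreover
$$|\rho(\tilde w)-s|\le1\qquad\text{and}\qquad2^{|\tilde w|}\ge2^{ks-1}v(w).$$
Take the functions $f_{\tilde w}$ of Proposition \ref{share}. The product of the classes $\tilde w\alpha$ is nonzero, so the open sets $\{f_{\tilde w}<1\}$ do not cover $X$. At a point $x$ outside their union,
$$2^{ks-1}v(T)\le\sum_{w\in T}2^{|\tilde w|}f_{\tilde w}(x)\le C2^{ks}\M(\Phi(x)).$$
This is the desired inequality.
\end{proof}

\section{Unions of families and the width of an arbitrary class}

Given families $\Phi$ over $X$ and $\Phi'$ over $X'$, their \emph{union} is the family $\Phi(x)+\Phi'(x')$ over $X\times X'$. Its mass is at most the sum of the masses. Since $\cZ$ is $(m-1)$-connected, it pulls $\lambda$ back to $\Phi^*\lambda+\Phi'^*\lambda$. We shall see that unions suffice to attain the bound of Theorem \ref{lower} for every class.

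\begin{thm}\label{main}
Let $1\le k<n$, and let $\alpha=\sum_{T\in\mathcal T}\lambda_T$ be a nonzero element of $H^*(\cZ)$, written in the basis $(\lambda_T)$. Then
$$c\min_{T\in\mathcal T}v(T)\le V(\alpha)\le C\min_{T\in\mathcal T}v(T).$$
\end{thm}

We first construct the pieces. For a tower $w$ and $1\le l\le m$, put $N_l(w)=2^{Q_0+\dots+Q_{l-1}}$. These numbers determine $w$, they are nondecreasing in $l$, and
\begin{equation}\label{vN}
v(w)=\prod_{l=1}^mN_l(w)^{\frac k{(n-l)(n-l+1)}}.
\end{equation}
Let $X_w=\R P^{N_1}\times\dots\times\R P^{N_m}$, and let $x_l\in H^1(X_w)$ be the generator coming from the $l$-th factor.

The upper bound in \eqref{guth} provides a family that detects $w\lambda$, but we need to know the pull-back of every class. The construction below is a dyadic relative of Guth's bend-and-cancel construction \cite{Gu} which gives this information.

\begin{lem}\label{family}
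For each tower $w$ there is a family $\Phi_w:X_w\to\cZ$, continuous in the mass norm, such that $\Phi_w^*\lambda=x_1\cdots x_m$ and $\M(\Phi_w)\le Cv(w)$.
\end{lem}

\begin{proof}
Assume that $B$ has radius $\frac14$. Choose translates $K_1,\dots,K_m$ of $I$ containing $B$ in their interiors, any two of which differ by a vector with irrational coordinates. Faces of dyadic cubes taken from different $K_l$ always meet transversally. So the intersection of mod 2 chains made of such faces, taken from different $K_l$, is well defined, multilinear and satisfies the Leibniz rule. All chains are considered as relative chains in $B$.

\medskip

\underline{Step 1}: Construction of the family.

Match the dyadic cubes of $K_l$ of generation $t$ with the intervals $[j2^{-nt},(j+1)2^{-nt}]\subset[0,1]$, in a way that respects inclusion between generations. Let $p_l$ be a nonzero real polynomial of degree at most $N_l$. Let $\Omega_l^t$ be the sum of those cubes of generation $t$ for which $p_l$ is positive just to the right of the left endpoint of the interval. In $B$, the cycle $\partial\Omega_l^t$ depends only on $[p_l]\in\R P^{N_l}$. Put
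$$F^t=\partial\Omega_1^t\cap\dots\cap\partial\Omega_m^t.$$

Call a cube of $K_l$ \emph{active} if its interval contains a root of $p_l$. Each generation has at most $2N_l$ active cubes, and $\Omega_l^{t+1}$ differs from $\Omega_l^t$ only in active cubes of generation $t$. Let $G_l^t$ be the set of points which lie on a dyadic hyperplane of generation $t$ of each of $K_1,\dots,K_l$. Inside any cube of side $2^{1-t}$, this set lies in at most $C$ planes of dimension $n-l$. Since $F^t$ is supported in $G_m^t$, we get
$$\M(F^{t+1}+F^t)\le CN_m2^{-tk}.$$
So $F^t$ converges in mass, uniformly on $X_w$, to a relative cycle $\Phi_w$.

For fixed $t$, a sufficiently small perturbation of $p_l$ changes $\Omega_l^t$ only in cubes that are active for $p_l$. It therefore changes $F^t$, and also $\Phi_w$, by a cycle of mass at most $CN_m2^{-tk}$. Hence $\Phi_w$ is continuous in mass.

\medskip

\underline{Step 2}: The mass bound.

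Let $W_l^t$ be the union of the boundaries of the children of all active cubes of $K_l$ of generation less than $t$. It contains the support of $\partial\Omega_l^t$ in $B$. Put $S_l^t=B\cap W_1^t\cap\dots\cap W_l^t$, and define
$$A_0=1,\qquad A_l=A_{l-1}^{\frac{n-l}{n-l+1}}N_l^{\frac1{n-l+1}}.$$
By \eqref{vN}, $A_m=v(w)$. We claim that $S_l^t$ is covered by $CA_l2^{t(n-l)}$ cubes of side $2^{-t}$.

This is clear for $l=0$. For $l\ge1$ we have $S_l^0=\emptyset$. The set $S_l^j\setminus S_l^{j-1}$ lies in $S_{l-1}^j$, and also in the union of the active cubes of generation $j-1$ of $K_1,\dots,K_l$. By induction it is covered by $C\min(A_{l-1}2^{j(n-l+1)},N_l)$ cubes of side $2^{-j}$. It also lies in $G_l^j$, so for $j\le t$ its part in each of these cubes is covered by $C2^{(t-j)(n-l)}$ cubes of side $2^{-t}$. As $n-l\ge1$,
$$\sum_{j\ge1}\min\big(A_{l-1}2^j,\ N_l2^{-j(n-l)}\big)\le CA_l,$$
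which proves the claim. Finally, $F^t$ has multiplicity one and is supported in $S_m^t\subset G_m^t$. Thus $\M(F^t)\le CA_m$.

\medskip

\underline{Step 3}: The cohomology class.

The cycle $\Phi_w$ is zero when one of the $p_l$ is constant. So $\Phi_w^*\lambda$ is divisible by each $x_l$, and it equals $0$ or $x_1\cdots x_m$. To decide which, we evaluate it on the torus $(\R P^1)^m$.

On this torus $\Phi_w$ is zero unless each $p_l$ has a root $r_l\in(0,1)$. Subdivide the cube $[0,1]^m$ of roots with mesh $2^{-nt}$. At a vertex, $\Phi_w=F^t$, and we may take for $\Omega_l^t$ the sum of the first $2^{nt}r_l$ cubes. A cell of the subdivision is a product of $m$ factors, each a vertex or an interval. Send it to the intersection of $m$ chains, the $l$-th being $\partial\Omega_l^t$ for a vertex and the corresponding cube of $K_l$ for an interval. By the Leibniz rule this is a chain map. The images of the cells of positive dimension have mass at most $C2^{-t}$, and the images of the $m$-cells add up to $[B]$. By (A1), $\Phi_w^*\lambda\ne0$.
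\end{proof}

Put $\Sigma_l(w)=N_1(w)+\dots+N_l(w)$. We write $w\preceq w'$ if $\Sigma_l(w)\le\Sigma_l(w')$ for all $l$. This is a partial order on towers. The next lemma is a form of the leading term computation of \cite{Se}.

\begin{lem}\label{triang}
One has $\Phi_{w'}^*(w\lambda)=0$ unless $w\preceq w'$. Moreover $\langle\Phi_w^*(w\lambda),[X_w]\rangle=1$.
\end{lem}

\begin{proof}
We compute $w(x_1\cdots x_m)$ in the polynomial ring. Consider a monomial whose exponents are powers of two. By the Cartan formula, $\Sq_i$ sends it to the sum of the monomials obtained by keeping a set of exponents with sum $i$ and doubling the others. Under each such choice, the sum $q_l$ of the first $l$ exponents becomes at least $\max(q_l,2q_l-i)$.

The letters of $w$ act in nonincreasing order. So at each letter $i$ we can choose to keep the first $i$ exponents, which are still equal to $1$. This sequence of choices gives equality for all $l$ at every step, and it ends with $\prod x_l^{N_l(w)}$. The function $\max(q,2q-i)$ is strictly increasing in $q$. Hence any other sequence of choices ends with $q_l\ge\Sigma_l(w)$ for all $l$, with strict inequality for some $l$. A monomial that is nonzero on $X_{w'}$ has $q_l\le\Sigma_l(w')$ for all $l$. Both assertions follow.
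\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A family that detects $\alpha$ detects one of its terms, so the lower bound follows from Theorem \ref{lower}.

Let $T_0\in\mathcal T$ minimize $v$, and let $D$ be the set of towers $w'$ such that $w'\preceq w$ for some $w\in T_0$. If $w'\preceq w$, then $N_l(w')\le mN_l(w)$ for all $l$. The $N_l$ are powers of two and the exponents in \eqref{vN} are positive. Summing geometric series, we obtain
$$v(D)\le Cv(T_0).$$

Among the sets $T\in\mathcal T$ contained in $D$, consider those of largest cardinality. Among these, choose $T'$ with $\sum_{w\in T'}\sum_l\Sigma_l(w)$ minimal. Let $\Phi$ be the union of the families $\Phi_{w'}$, $w'\in T'$, over $X=\prod_{w'\in T'}X_{w'}$. Its mass is at most $Cv(D)$, so it suffices to show that $\Phi^*\alpha\ne0$.

Steenrod squares are additive, so $\Phi^*(w\lambda)=\sum_{w'\in T'}\Phi_{w'}^*(w\lambda)$. Hence, for $T\in\mathcal T$,
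$$\langle\Phi^*\lambda_T,[X]\rangle=\sum_{f:T\to T'}\ \prod_{w'\in T'}\Big\langle\prod_{f(w)=w'}\Phi_{w'}^*(w\lambda),\ [X_{w'}]\Big\rangle.$$
Suppose that $f$ gives a nonzero term. Then $f$ is surjective, because each $X_{w'}$ has positive dimension. Also $w\preceq f(w)$ for all $w\in T$, by Lemma \ref{triang}, and so $T\subset D$. The maximality of $|T'|$ forces $f$ to be bijective. The minimality condition then forces $f(w)=w$ for all $w$. Thus $T=T'$ and $f$ is the identity, and this term equals $1$ by Lemma \ref{triang}. Therefore $\langle\Phi^*\alpha,[X]\rangle=1$.
\end{proof}

\begin{cor}
For every tower $w$, one has $V(w\lambda)\asymp v(w)$.
\end{cor}

\begin{rem}
(i) The lower bound holds for all families that are continuous in the flat topology, while the families giving the upper bound are continuous in mass. So Theorem \ref{main} is unchanged if one requires mass continuity, or no concentration of mass as in \cite{LMN}.

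\noindent(ii) We do not prove that $V(\Sq_i^Q\lambda)\,2^{-Q(n-k-i)/(n-i)}$ converges as $Q\to\infty$ when $1\le i<m$. The corollary shows that this is the right normalization for the question asked in \cite{LMN}.
\end{rem}

For arbitrary classes, the inequalities of \cite{CE} have the following counterpart. The left inequality is the one expected from disjoint balls. The right one is not formal, since a union of families detecting the $\alpha_j$ need not detect their product.

\begin{cor}
For any nonzero classes $\alpha_1,\dots,\alpha_p$, with constants independent of $p$,
$$c\Big(\sum_jV(\alpha_j)^{n/m}\Big)^{m/n}\le V(\alpha_1\cdots\alpha_p)\le C\sum_jV(\alpha_j).$$
Up to constants, the left bound is attained when all the $\alpha_j$ equal $\lambda$, and the right bound when $\alpha_j=w_j\lambda$ for distinct towers $w_j$.
\end{cor}

\begin{proof}
Write monomials as $\prod(w\lambda)^{a_w}$, over the towers with $Q_0=0$, and put $E(a)=\sum a_w^{m/n}v(w)$. By Theorem \ref{main} and binary expansion of the $a_w$, the width of a class is comparable to the least value of $E$ on its monomials. The function $E^{n/m}$ is superadditive, by the reverse Minkowski inequality. This gives the left bound.

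For the right bound, let $a^j$ minimize $E$ among the monomials of $\alpha_j$, and put $a=\sum a^j$. Set equal to zero the generators with $a_w=0$, and grade the remaining polynomial ring by the differential $\ell$ of $E$ at $a$. The lowest homogeneous parts of the $\alpha_j$ have a nonzero product. So $\alpha_1\cdots\alpha_p$ contains a monomial $a'$ in the remaining generators with $\ell(a')\le\ell(a)$. By concavity and subadditivity, $E(a')\le E(a)\le\sum E(a^j)$.
\end{proof}

\begin{cor}\label{count}
The counting function $N(L)$ satisfies \eqref{count0} as $L\to\infty$.
\end{cor}

\begin{proof}
By Theorem \ref{main},
$$\#\{T:v(T)\le cL\}\le N(L)\le\#\{T:v(T)\le CL\}.$$
Let $\nu(t)$ be the number of towers with $v(w)\le2^t$. Counting lattice points in a simplex gives
$$\nu(t)=\frac{t^m}{m!}\prod_{i=0}^{m-1}\frac{n-i}{m-i}+O(t^{m-1})=\frac1{m!}\binom nkt^m+O(t^{m-1}).$$
In particular $\nu(t+1)-\nu(t)=O(t^{m-1})$, and the sum of $v$ over these towers is $O(2^tt^{m-1})$.

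Put $t=\tau-(m-1)\log_2\tau$. For a large constant $C'$, every set $T$ of towers with $v(w)\le2^{t-C'}$ has $v(T)\le cL$. So $\log_2N(L)\ge\nu(t-C')$. In the other direction,
$$N(L)\le\sum_Te^{2^{-t}(CL-v(T))}=e^{C\tau^{m-1}}\prod_w\big(1+e^{-2^{-t}v(w)}\big).$$
The factors with $v(w)\le2^t$ are at most $2$. The logarithms of the others add up to $O\big(\sum_{j\ge0}(t+j)^{m-1}e^{-2^j}\big)=O(\tau^{m-1})$. Hence $\log_2N(L)=\nu(t)+O(\tau^{m-1})$, and expanding $t^m$ gives \eqref{count0}.
\end{proof}

\subsection*{Widths of compact Riemannian manifolds}
$ $\\
Let $M$ be a compact connected Riemannian $n$-manifold, possibly with boundary. The procedure in (A1) defines a class $\lambda$ on the space of null-homologous relative $k$-cycles of $M$. It is the pull-back of the class of a coordinate ball under restriction. Each nonzero $\alpha=\sum_{T\in\mathcal T}\lambda_T$ therefore has a width $V_M(\alpha)$. When $H_j(M,\partial M)=0$ for $k<j<n$, as for spheres, these are all the nonzero cohomology classes.

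\begin{thm}
There is a constant $C_M$ such that, for every nonzero $\alpha=\sum_{T\in\mathcal T}\lambda_T$,
$$C_M^{-1}\min_{T\in\mathcal T}v(T)\le V_M(\alpha)\le C_M\min_{T\in\mathcal T}v(T).$$
\end{thm}

\begin{proof}
The lower bound follows by restricting cycles to a coordinate ball. For the upper bound, take a smooth triangulation of $M$ and a map $f$ from $M$ to the interior of the ball $B$ of Lemma \ref{family}, affine on simplices. Choose the images of the vertices generically. Then every simplex is embedded, transversally to the countably many planes that occur in that lemma. Taking preimages under $f$ commutes with the relative boundary on the polyhedral chains used there. It multiplies masses by at most a constant, and it sends $[B]$ to $[M]$. So Lemma \ref{family} holds in $M$, and the proof of Theorem \ref{main} applies unchanged.
\end{proof}

\end{document}
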